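\documentclass[10pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\x{\mathbf{x}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}\def\cZ{\mathcal{Z}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{The Bahri--Lions conjecture near the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the forced problem
$$-\Delta u=|u|^{p-1}u+h(x),\qquad u\in H^1_0(\Omega),$$
in an arbitrary bounded smooth domain $\Omega$ of $\R^N$, $N\ge3$. Bahri and Lions proved that it has infinitely many solutions if $1<p<\frac N{N-2}$, and conjectured that the same holds for all $1<p<\frac{N+2}{N-2}$. We prove this for every $p$ in an interval $(p_\Omega,\frac{N+2}{N-2})$ which depends only on $\Omega$, and every $h\in L^q(\Omega)$ with $q\ge2$, $q>\frac N2$. The solutions change sign. The proof uses no symmetry, and it allows potentials, nonzero boundary values and nonlinearities that are not asymptotically odd.
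\end{abstract}

\section{Introduction}

The subject of this paper is the number of solutions of the problem
\begin{equation}\label{eq:BL}
-\Delta u=|u|^{p-1}u+h(x),\qquad u\in H^1_0(\Omega),
\end{equation}
where $\Omega$ is a bounded smooth domain in $\R^N$, $N\ge3$, and $1<p<p^*:=\frac{N+2}{N-2}$.

If $h=0$, the energy is even, and the symmetric mountain pass theorem \cite{ar} gives infinitely many solutions. Most multiplicity theorems for superlinear equations rest on this symmetry. A recent instance is due to Clapp and Culebro \cite[Theorem 1.1]{cc}, who obtain infinitely many sign-changing solutions of $-\Delta u+V(x)u=f(u)$ in bounded domains for odd double-power nonlinearities. Problem \eqref{eq:BL} is the classical test of whether oddness is needed.

Bahri and Berestycki \cite{bb}, Struwe \cite{s} and Rabinowitz \cite{r} showed that infinitely many solutions survive for every $h\in L^2(\Omega)$ if $p$ is small enough. In 1988 Bahri and Lions \cite{bl} reached the range $p<\frac N{N-2}$; see also Tanaka \cite{t}. The assertion that $p<p^*$ suffices is known as the Bahri--Lions conjecture. Bahri \cite{b} had proved it for a residual set of functions $h$. For nonzero boundary values, Bolle, Ghoussoub and Tehrani \cite{bgt} reached $p<\frac{N+1}{N-1}$. The method behind the results for a given $h$ compares the perturbation with the gaps between the minimax values of the even functional, and this comparison gets worse as $p$ grows.

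Molle and Passaseo \cite{mp2} proposed another approach, based on functions whose nodal regions form a chequered pattern. A recent preprint of Li and Li \cite{ll} announces infinitely many solutions for nonsymmetric problems under the Ambrosetti--Rabinowitz condition, without addressing sign-changing solutions. We have not verified it and do not use it. We know of no published result that covers a general domain and all smooth $h$ for any exponent $p>\frac{N}{N-2}$.

Our purpose is to prove the conjecture in \emph{every domain} for \emph{all exponents near the critical one}.

\begin{theorem}\label{thm:main1}
For every bounded smooth domain $\Omega\subset\R^N$, $N\ge3$, there is $p_\Omega<p^*$ with the following property: if $p_\Omega<p<p^*$ and $h\in L^q(\Omega)$ with $q\ge2$ and $q>\frac N2$, then \eqref{eq:BL} has infinitely many sign-changing solutions.
\end{theorem}

The number $p_\Omega$ does not depend on $h$, and for $N=3$ every $h\in L^2(\Omega)$ is allowed. The theorem does not settle the whole conjecture. It says nothing about $\frac N{N-2}\le p\le p_\Omega$, and for $N\ge4$ it asks for more than $h\in L^2$.

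Theorem \ref{thm:main1} is a special case of a result on the problem
\begin{equation}\label{eq:problem}
-\Delta u=f(u)+g(x,u)+h(x)\ \text{ in }\Omega,\qquad u=u_\partial\ \text{ on }\partial\Omega,\qquad f(t):=At_+^p-t_-^p,
\end{equation}
where $A>0$ and $t_\pm:=\max\{\pm t,0\}$. The hypotheses are these.
\begin{itemize}
\item[$(g_1)$] The functions $g,\partial_tg,D_xg,D_x^2g$ are continuous on $\overline\Omega\times\R$, and $|g|+|t\partial_tg|+|D_xg|+|D_x^2g|=o(|t|^p)$ as $|t|\to\infty$, uniformly in $x$.
\item[$(h_1)$] $h\in L^q(\Omega)$ with $q\ge2$ and $q>\frac N2$, and $u_\partial\in C^2(\overline\Omega)$.
\end{itemize}

\begin{theorem}\label{thm:main2}
There is $p_0<p^*$, depending only on $\Omega$ and $A$, such that, if $p_0<p<p^*$ and $(g_1)$, $(h_1)$ hold, then for every large $k\in\mathbb N$ the problem \eqref{eq:problem} has a solution $u_k\in H^1(\Omega)\cap C(\overline\Omega)$ with
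$$C^{-1}k^{\frac2{N(p-1)}}\le\max_{\overline\Omega}(\pm u_k)\le Ck^{\frac2{N(p-1)}},$$
for both signs and some $C$ independent of $k$.
\end{theorem}

\begin{examples}
\begin{itemize}
\item[$(a)$] If $V\in C^2(\overline\Omega)$ and $p_0<p<p^*<r$, the equation
$$-\Delta u+V(x)u=\frac{Au_+^r-u_-^r}{1+|u|^{r-p}},\qquad u\in H^1_0(\Omega),$$
has infinitely many sign-changing solutions. This is a double-power equation of the type studied in \emph{\cite{cc}}, but it is not odd unless $A=1$.
\item[$(b)$] If $p_\Omega<p<p^*$, every $C^2$ function on $\partial\Omega$ is the trace of infinitely many solutions of $-\Delta u=|u|^{p-1}u$.
\end{itemize}
\end{examples}

The solution $u_k$ consists of $k$ positive peaks spread over a flat negative background. The peaks repel each other like electric charges, and the background neutralizes them. For $p$ near $p^*$ the peaks are small compared with their mutual distances, uniformly in $k$.

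It is natural to minimize the energy over the background and maximize over the positions. The difficulty is that the background has a number of unstable directions of order $k$, so the minimizer need not be unique and the max-min value need not be critical. We remove this instability by a further maximization, over small Lipschitz deformations of the domain. Theorem \ref{thm:principle} shows that the resulting value is attained with no deformation, and that it retains its maximality when a single peak is relocated. This yields the pointwise bounds that make all constraints inactive.

Several ingredients come from earlier work. Maximization over the positions of many peaks appears in \cite{lnw,cps}, and peaks on a negative background appear in \cite{dy,mp1}. The relocation of one particle is an argument of Lieb for Coulomb systems; see \cite{lry}. The inner maximization is a proximal regularization, whose convexifying effect on strongly coupled saddle problems is known in optimization \cite{glwm}. We also use the Lipschitz truncation of Acerbi and Fusco \cite{af}.

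Section 2 reduces the problem to a functional of the peaks and the background. Section 3 contains the variational principle. Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section 4.

\section{A reduced functional}

From now on, every statement is meant for $p$ close enough to $p^*$, depending only on $\Omega$ and $A$, and then for $k\ge k_0$. The number $k_0$ may also depend on $p$, $g$, $u_\partial$ and an upper bound for $\|h\|_q$. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $\Omega$ and $A$. A quantity is $o(1)$ if it is bounded by a function of $p$ that tends to $0$ as $p\to p^*$. Until the last paragraph of the paper we assume that $h$ is smooth.

\subsection{The approximate solutions}

Let $\Gamma$ be the fundamental solution of $-\Delta$. Put $f_+(t):=At_+^p$, and let $F,F_+$ be the primitives of $f,f_+$ that vanish at $0$. Let $W_p$ be the radial solution of $-\Delta W_p=(W_p)_+^p$ with $W_p(0)=1$. As $p<p^*$, it has a zero. Beyond this zero it is harmonic, and it decreases to a limit $-\tau<0$. Set $W(y):=(1+\frac{|y|^2}{N(N-2)})^{-(N-2)/2}$.

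\begin{lemma}\label{lem:bubble}
As $p\to p^*$, we have $W_p\to W$ in $C^2_{\rm loc}$, $\tau\to0$ and $\int(W_p)_+^p\to\int W^{p^*}$. Moreover, $W_p+\tau\asymp W$, $|y|^j|D^jW_p|\le CW$ for $j=1,2$, and $|\nabla W_p|\asymp|y|^{1-N}$ for $|y|\ge1$.
\end{lemma}

\begin{proof}
The local convergence is continuous dependence for the radial equation. We recall the proof of the bound $W_p\le W$ of Atkinson and Peletier \cite{ap}. While $W_p>0$, the function
$$r^NW_p'^2+(N-2)r^{N-1}W_pW_p'+\tfrac{N-2}Nr^NW_p^{p+1}$$
has derivative $(\frac{(N-2)(p+1)}N-2)r^NW_p^pW_p'\ge0$, so it is nonnegative. This says that $-W_p'/(rW_p^{N/(N-2)})$ is nondecreasing, hence at least $1/N$. Integration gives $W_p\le W$. The remaining claims follow from $W_p+\tau=\Gamma*(W_p)_+^p$, the radial equation and dominated convergence.
\end{proof}

Let $\mu:=A^{-1/2}\tau^{(p-1)/2}$. For $a$ near $1$, define
$$U_a(x):=a\tau^{-1}(W_p+\tau)(a^{(p-1)/2}x/\mu),\qquad\omega_a:=-\Delta U_a=f_+(U_a-a).$$
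Then
$$\int\omega_a=Qa^{-\kappa},\qquad\kappa:=\tfrac{(N-2)(p-1)}2-1=1+o(1),\qquad Q\asymp\tau^{-1}\mu^{N-2}\asymp\tau^\kappa .$$
The support of $\omega_a$ is a ball of radius $\asymp Q^{1/(N-2)}$, outside of which $U_a=Qa^{-\kappa}\Gamma$. Also,
\begin{equation}\label{eq:U}
|x|^j|D^j\partial_a^lU_a|\le CU_a\asymp Q(\mu+|x|)^{2-N}\qquad\text{for }j+l\le2 .
\end{equation}
We fix the scales
$$s:=e^{-\sqrt{|\log\tau|}},\qquad\sigma:=s^{1.9},\qquad\gamma:=s^{2.1},\qquad\beta:=s^{2.3},\qquad\delta:=s^{1.2}.$$
We write $O(s^\infty)$ for a quantity that is $O(s^n)$ for every $n$. Positive powers of $\tau$ are of this kind. By our convention, so is anything that tends to $0$ as $k\to\infty$ with $p$ fixed. Note that $|\log\tau|=|\log s|^2$.

\medskip
\emph{The background.} Define $R$ by $R^N|\Omega|=kQ$, and put $D:=R\Omega$ and $d:=\dist(\cdot,\R^N\smallsetminus D)$. A bar over a function on $D$ denotes its mean value. Let $v$ be the increasing solution of $v''=-v^p$ on an interval $[0,T]$ with $v(0)=0$, $v(T)=1$ and $v'(T)=0$, extended by $1$. Set
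$$u_0:=-v(d),\qquad K:=\{d>T\}.$$
Then $u_0\in C^{1,1}(\overline D)$, and
\begin{equation}\label{eq:u0}
-\Delta u_0=f(u_0)+1_K+O(1/R),\qquad1+u_0\asymp(T-d)_+^2 .
\end{equation}
There is $\zeta\in C^2(\overline D)$ such that
\begin{equation}\label{eq:zeta}
\zeta\asymp1,\qquad|\Delta\zeta|\le C,\qquad-\Delta\zeta-f'(u_0)\zeta\ge c\ \text{ in }\{d<T+c\}.
\end{equation}
Indeed, $v'$ solves $z''+pv^{p-1}z=0$ and is positive on $[0,T)$. Add to it a small positive multiple of a solution of $z''+pv^{p-1}z=-1$ with $z(T)=1$. Extend the sum to a positive $C^2$ function that is constant beyond $T+1$, and compose it with $d$.

Let $M:=R^{2/(p-1)}$. In \eqref{eq:problem} we take as new unknown $M^{-1}u(\cdot/R)$ minus the product of $M^{-1}u_\partial(\cdot/R)$ with a fixed cut-off function of $d$, equal to $1$ near $0$ and supported in $[0,T/4)$. The problem becomes
\begin{equation}\label{eq:rescaled}
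-\Delta u=f(u)+g_R(x,u)+h_R,\qquad u\in H^1_0(D),\qquad h_R:=M^{-p}h(\cdot/R).
\end{equation}
As $k\to\infty$, uniformly for bounded $t$, the functions $g_R,\partial_tg_R$ tend to $0$ in $D$, and $RD_xg_R$, $R^2D^2_xg_R$ tend to $0$ in $K$. Since $\frac{2p}{p-1}>\frac{N+2}2$, we also have
\begin{equation}\label{eq:h}
\|h_R\|_q+R\|h_R\|_2\to0 .
\end{equation}
The energy of \eqref{eq:rescaled} is
$$I(u):=\int\Big(\tfrac12|\nabla u|^2-F(u)\Big)-J(u),\qquad J(u):=\int\Big(h_Ru+\int_0^ug_R(x,t)\,dt\Big).$$

Let $H$ be the fundamental solution of $-\Delta+s^{-2}$ in $\R^N$. Then $\int H=s^2$, $H\asymp\Gamma$ in $B_{2s}$, and
$$H+|x||\nabla H|\le CH^\sharp,\qquad H^\sharp(x):=|x|^{2-N}e^{-|x|/(2s)}.$$
Let $G$ be the inverse of $-\Delta+s^{-2}$ in $D$ with Dirichlet conditions. Its kernel lies between $0$ and $H$. We put $S:=s^{-2}G$ and $\|\chi\|_s^2:=\int(|\nabla\chi|^2+s^{-2}\chi^2)$, and write $\|\cdot\|_{s}'$ for the dual norm.

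\medskip
\emph{The configurations.} Let $\cA_\Theta$ be the compact set of all $\x=(x_1,\dots,x_k)$ such that, for every $i$,
$$d(x_i)\ge T-\Theta s,\qquad Q\,\#\{j\ne i:|x_j-x_i|<r\}\le\Theta s^2r^{N-2}\quad\text{for }0<r\le s.$$
Set $\Pi_i:=1+u_0+Q\sum_{j\ne i}H(\cdot-x_j)$.

\begin{lemma}\label{lem:admissible}
There is a constant $\Theta$ such that $\cA:=\cA_\Theta$ is nonempty and, for $\x\in\cA$, the following hold.
\begin{itemize}
\item[$(a)$] If $z\in D$ and $\Pi_i(z)\le4s^2$, replacing $x_i$ by $z$ gives a point of $\cA$.
\item[$(b)$] If $\Pi_i(x_i)\le4s^2$ for all $i$, then $\x$ is an interior point of $\cA$.
\end{itemize}
\end{lemma}

\begin{proof}
For large $\Theta$, the set $\cA_\Theta$ contains any $k$ points of $K\cap(Q/2)^{1/N}\mathbb Z^N$. If $\Pi_i(z)\le4s^2$, then
$$d(z)\ge T-C_1s,\qquad Q\,\#\{j\ne i:|x_j-z|\le2r\}\le C_1s^2r^{N-2}\quad\text{for }r\le s,$$
with $C_1$ independent of $\Theta$. Take $\Theta>C_1$. This gives $(b)$, and the conditions at $z$ in $(a)$. If $l\ne i$ and $|x_l-z|<r$, then $B_r(x_l)\subset B_{2r}(z)$. Counting $x_l$ in place of $z$ gives the condition at $x_l$.
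\end{proof}

Let $\cX$ be the set of vector fields on $\R^N$ that vanish outside $\{d>T+s\}$ and have Lipschitz constant at most $s^2$. For $X\in2\cX$, the map $\id+X$ is bi-Lipschitz and preserves $D$, $K$ and $u_0$. By a covering argument we may fix $\Theta'$ so that all these maps send $\cA$ into the interior of $\cA':=\cA_{\Theta'}$.

Let $\x\in\cA'$, and define $\eta$ by $(10\eta)^{N-2}=Q/(\Theta's^2)$. Then $|x_i-x_j|\ge10\eta$ for $i\neq j$, and $Q^{1/(N-2)}=o(\eta)$. The numbers $\eta$, $\mu/\eta$ and $\eta^N/Q$ are $O(s^\infty)$. For every $z$,
\begin{equation}\label{eq:sum}
Q\,\#\{j:x_j\in B_r(z)\}\le C(s^2r^{N-2}+r^N)\ \text{ if }r\ge\eta,\qquad Q\sum_{|x_j-z|\ge\eta}H^\sharp(z-x_j)\le Cs^2|\log\tau|=o(\sigma).
\end{equation}
The second bound follows from the first by a dyadic decomposition. The set $\cB:=\bigcup_iB_\eta(x_i)$ fills a proportion $O(s^\infty)$ of any ball of radius at least $\delta$.

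\medskip
\emph{The functional.} Let $\theta$ be a standard radial mollifier with support $\overline B_\delta$. For a radial probability density $\vartheta$, put $\Gamma_\vartheta:=\Gamma-\vartheta*\Gamma\ge0$. Let
$$\Xi:=\{\xi=(a,m)\in\R^k\times L^\infty(D):|a_i-1|\le s^2\text{ for all }i,\ |m|\le\gamma\}.$$
Write $U_i,\omega_i,\theta_i$ for the translates of $U_{a_i},\omega_{a_i},\theta$ to $x_i$, and $Q_i:=Qa_i^{-\kappa}$. For $\phi\in H^1_0(D)$, set
$$b_i:=U_i-Q_i\theta_i*\Gamma,\quad b:=\sum_ib_i,\quad\rho:=\sum_iQ_i\theta_i,\quad u:=u_0+b+\phi,\quad\psi_i:=u-U_i+a_i .$$
By Newton's theorem, $b_i\ge0$ and $b_i$ is supported in $\overline B_\delta(x_i)$. By \eqref{eq:sum}, $\rho\le Cs^{-0.4}$, and $\rho$ has bounded averages on cubes of side $s$. Poincar\'e's inequality on these cubes gives
\begin{equation}\label{eq:trace}
Q\sum_i\Big(\int\theta_i\chi\Big)^2\le C\int\rho\chi^2\le C\int_{d>T-Cs}\chi^2+Cs^{1.6}\int|\nabla\chi|^2 .
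\end{equation}

The solutions in $D^{1,2}(\R^N)$ of $-\Delta\chi=p^*W^{p^*-1}\chi$ are the linear combinations of $\cZ_0:=W+\frac2{N-2}y\cdot\nabla W$ and $\cZ_l:=\partial_lW$, $1\le l\le N$; see \cite{be}. Fix $Z_0,\dots,Z_N\in C_c^\infty(B_1)$ with $\int Z_j\cZ_l=\delta_{jl}$, and put
$$Z_{ij}:=\mu^{-2}Z_j\Big(\frac{\cdot-x_i}\mu\Big),\qquad c_{ij}(\chi):=\int Z_j(y)\chi(x_i+\mu y)\,dy.$$
For $|\lambda|\le\gamma/4$ we define
\begin{equation}\label{eq:F}
\cF(\x,\xi,\lambda,\phi):=I(u)+\frac1{2s^2}\int(\phi-m)^2+\frac{\mu^{N-2}}2\sum_{i,j}c_{ij}(\psi_i)^2+\frac{|D|}{2s}(\bar m-\lambda)^2 .
\end{equation}
The last three terms will vanish at the critical point that we are going to find.

The potential felt by the $i$-th peak, and the total potential, are
$$\Phi_i:=\Pi_i+H*(s^{-2}m-1_K),\qquad\Phi:=\Phi_i+QH(\cdot-x_i),$$
where $m$ is extended by zero. For $\dot\xi=(\dot a,\dot m)$ and $\chi:=S\dot m$, we put
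\begin{align*}
\|\dot\xi\|^2&:=Q|\dot a|^2+\|\chi\|_{H^1}^2+s^{-2}\|\chi-\dot m\|_2^2,\\
\mathfrak q(\dot\xi)&:=\int\big(|\nabla\chi|^2-f'(u_0)\chi^2+s^{-2}(\chi-\dot m)^2\big)+Q\sum_i\Big(\dot a_i^2+2\dot a_i\int\theta_i\chi\Big)+\frac{|D|}s\,\overline{\dot m}^{\,2}.
\end{align*}
Note that $\|\dot m\|_2\le C\|\dot\xi\|$. For a compactly supported Lipschitz field $Y$, we put
$$Y^*(x):=\operatorname*{ess\,sup}_z\,(1+|x-z|)^{-N}|DY(z)|,\qquad\|Y\|:=\|Y^*\|_{L^2(\R^N)}.$$
The values of $Y^*$ in any unit ball are comparable.

The rest of this section proves the following result.

\begin{theorem}\label{thm:reduction}
For $\x\in\cA'$, $\xi\in\Xi$ and $|\lambda|\le\gamma/4$, there is a unique $\phi\in H_0^1(D)$ with $\|\phi\|_\infty\le\sigma$ and $\partial_\phi\cF=0$. The value $E(\x,\xi,\lambda)$ of $\cF$ at this $\phi$ has the following properties.
\begin{itemize}
\item[$(a)$] For fixed $k$, the first derivatives of $E$ are bounded, and they are continuous when $\Xi$ carries the norm $\|\cdot\|$. With $\nu:=(\bar m-\lambda)/s$,
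$$\partial_mE=s^{-2}(m-\phi)+\nu,\qquad\partial_\lambda E=-|D|\nu,\qquad\partial_{a_i}E=\kappa Q\big(a_i-1+\Phi_i(x_i)+O(\beta)\big).$$
\item[$(b)$] If $\x'\in\cA'$ is obtained from $\x$ by replacing $x_i$ with $z$, then
$$E(\x',\xi,\lambda)-E(\x,\xi,\lambda)=Q\big(\Phi_i(x_i)-\Phi_i(z)+O(\beta)\big).$$
\item[$(c)$] On Lipschitz fields $X$ vanishing outside $\{d>T+s\}$, the function
$$\cG(\x,\lambda;X,\xi):=E\big((\id+X)\x,\,(a,m\circ(\id+X)^{-1}),\,\lambda\big)$$
is of class $C^2$ in $(X,\xi)$ for the Lipschitz and $L^\infty$ norms. Its second differential at $(0,\xi)$ in the direction $(Y,\dot\xi)$ is
$$\mathfrak q(\dot\xi)+2\int S\dot m\,\dv Y+o(1)\big(\|Y\|^2+\|\dot\xi\|^2\big).$$
\end{itemize}
\end{theorem}

\subsection{The linear theory}

The effect of the peaks on the linearized equation is measured by the weight
$$w:=\sum_iw_i,\qquad w_i:=\big(1+\mu^{-2}(1+|\cdot-x_i|/\mu)^{-5/2}\big)1_{B_\eta(x_i)}.$$
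In $B_\eta(x_i)$ we have $U_i^{p-1}+|Z_{ij}|\le Cw_i$. Also, $\mu^{N-2}c_{ij}(\chi)^2\le C\int w_i\chi^2$. Let $d_\x:=\min_i|\cdot-x_i|$.

\begin{lemma}\label{lem:weight}
\begin{itemize}
\item[$(a)$] $\int w_i=Q\,O(s^\infty)$ and $H*w\le C(1+d_\x/\mu)^{-1/2}+O(s^\infty)$. The functions $H*1_\cB$ and $H*(w1_{\{d_\x\ge\beta\eta\}})$ are uniformly $O(s^\infty)$.
\item[$(b)$] $\int w\chi^2\le C\|\chi\|_s^2$ for $\chi\in H_0^1(D)$, and $\int w(S\dot m)^2\le O(s^\infty)\|\dot m\|_2^2$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a):$ We have $\int w_i\le C(\eta^N+\mu^{1/2}\eta^{N-5/2})$. By \eqref{eq:sum}, the peaks at distance at least $2\eta$ from a point contribute $O(s^\infty)$ to $H*w$ there. For the remaining peak, use $\Gamma*(1+|y|)^{-5/2}\le C(1+|y|)^{-1/2}$ and $\int_{|y|>r}|y|^{2-N-5/2}\le Cr^{-1/2}$.

$(b):$ The first inequality follows from $Gw\le C$ and Schur's test. For the second, split $H=H_1+H_2$ with $H_1:=H1_{B_\eta}$. Then
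$$\int w(H_j*|\dot m|)^2\le\|H_j\|_1\|H_j*w\|_\infty\|\dot m\|_2^2,$$
and both $\|H_1\|_1$ and $\|H_2*w\|_\infty$ are $O(s^\infty)$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\cV\chi:=V\chi-\sum_{i,j}c_{ij}(\chi)Z_{ij}$, where $|V|\le C(1+w)$ and $\mu^2V(x_i+\mu y)=p^*W^{p^*-1}(y)+o(1)$, locally uniformly in $y$ and uniformly in $i$. Then $1-G\cV$ has a uniformly bounded inverse, both on $L^\infty(D)$ and on $(H^1_0(D),\|\cdot\|_s)$.
\end{lemma}

\begin{proof}
Since $G\cV$ is compact, an a priori bound suffices. Suppose that $\|\chi\|_\infty=1$ and $\|\chi-G\cV\chi\|_\infty\to0$ along a sequence $p\to p^*$. By Lemma \ref{lem:weight},
$$|\chi|\le o(1)+C(1+d_\x/\mu)^{-1/2}.$$
Hence $|\chi|\ge\frac12$ somewhere in a ball $B_{C\mu}(x_i)$. By elliptic estimates, a subsequence of $(G\cV\chi)(x_i+\mu\,\cdot)$ converges locally uniformly to a function $\chi_\infty\ne0$ with
$$-\Delta\chi_\infty=p^*W^{p^*-1}\chi_\infty-\sum_j\Big(\int Z_j\chi_\infty\Big)Z_j,\qquad|\chi_\infty|\le C(1+|y|)^{-1/2}.$$
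Iterating the representation of $\chi_\infty$ as a Newtonian potential gives $|\chi_\infty|\le CW$ and $\chi_\infty\in D^{1,2}$. Testing with $\cZ_l$ gives $\int Z_l\chi_\infty=0$ for all $l$. So $\chi_\infty$ is a combination of the $\cZ_l$ with zero coefficients, a contradiction.

On $H_0^1(D)$ the operator $G\cV$ is compact and self-adjoint, and its eigenfunctions with nonzero eigenvalue are bounded. By the $L^\infty$ bound, its spectrum stays at a fixed distance from $1$.
\end{proof}

\subsection{The reduction}

Put $f_0(x,t):=f(t)$ if $d(x)<T/2$, and $f_0(x,t):=f(\min\{t,0\})$ otherwise. Let $F_0$ be its primitive in $t$. If $\|\phi\|_\infty\le2\sigma$, then \eqref{eq:sum} gives $u=u_0+O(\sigma)$ outside $\cB$ and $\psi_i=O(\sigma)$ in $B_\eta(x_i)$. Hence $f(u)=f_0(x,u)+1_\cB f_+(u)$. By \eqref{eq:u0}, the equation $\partial_\phi\cF=0$ reads
\begin{equation}\label{eq:phi}
\phi=G\big(\rho-1_K+s^{-2}m+\cR_1+\cR_2+\cR_3\big),
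\end{equation}
where
$$\cR_1:=f_0(x,u)-f(u_0),\qquad\cR_2:=1_\cB f_+(u)-\sum_i\omega_i-\sum_{i,j}c_{ij}(\psi_i)Z_{ij},\qquad\cR_3:=g_R(x,u)+h_R+O(1/R).$$
These terms satisfy
\begin{equation}\label{eq:R}
|\cR_1|\le C(\sigma+1_\cB),\qquad|\cR_2|\le C\sigma w,\qquad\|G\cR_3\|_\infty=O(s^\infty).
\end{equation}
The last bound uses \eqref{eq:h} and $q>N/2$.

\begin{lemma}\label{lem:phi}
Equation \eqref{eq:phi} has a unique solution with $\|\phi\|_\infty\le\sigma$. It has the following properties.
\begin{itemize}
\item[$(a)$] Let $\phi_1:=G(\rho-1_K+s^{-2}m+\cR_1)$. Then $\phi-\phi_1$ is $O(\sigma)$ in $\cB$ and $O(s^\infty)$ outside $\cB$. Moreover,
$$1+u_0+\phi_1=\theta*\Phi+O(\beta)\qquad\text{in }\{d\ge T/2\}.$$
\item[$(b)$] Let $\vartheta\le C\delta^{-N}$ be a radial probability density supported in $\overline B_{2\delta}$. If $d(z)\ge T/2$ and $|z-x_j|\ge\eta$ for all $j\ne i$, then
$$\Phi_i(z)=\vartheta*\Phi(z)+\sum_{j\ne i}Q_j\Gamma_\vartheta(z-x_j)+O(\beta).$$
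\item[$(c)$] $\sup_z\int_{B_1(z)}|\nabla\phi|^2=o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
At $\phi=0$ we have $|\psi_i|\le Cs^2|\log\tau|$ in $B_\eta(x_i)$, and the right-hand side of \eqref{eq:phi} is $o(\sigma)$ in $L^\infty$. Its derivative with respect to $\phi$ is $G\cV$, with $V=f'(u)+\partial_tg_R$. On the ball $\|\phi\|_\infty\le\sigma$, the function $V$ varies by $o(1)(1+w)$, so $G\cV$ varies by $o(1)$ in operator norm. Lemma \ref{lem:linear} and the contraction principle give existence and uniqueness.

$(a):$ The first claim follows from \eqref{eq:R} and Lemma \ref{lem:weight}, which also give $G\cR_1=O(s^2\sigma)$. In $\{d\ge T/2\}$, replacing $G$ by convolution with $H$ causes an error $O(e^{-c/s})$, by the maximum principle. Replacing $Q_j$ by $Q$ causes an error $O(s^2\sigma)$. The function $1+u_0+H*(s^{-2}m-1_K)$ has bounded Laplacian, so a radial average at scale $\delta$ changes it by $O(\delta^2)$.

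$(b):$ We have $H-\vartheta*H=\Gamma_\vartheta-s^{-2}\Gamma_\vartheta*H$, and Newton's theorem gives $\Gamma_\vartheta*H\le C\delta^2H^\sharp$. Now use \eqref{eq:sum}, the last sentence of $(a)$, and the bounds $\delta^2|\log\tau|\le\beta$ and $Q\,\vartheta*H=O(s^\infty)$.

$(c):$ By \eqref{eq:phi} and \eqref{eq:R}, $\int_{B_2(z)\cap D}|\Delta\phi|\le C\sigma s^{-2}$. Multiplying by $\phi$ times a cut-off function gives the bound $C\sigma^2s^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
The contraction argument applies in a neighborhood of the parameter set. The solution $\phi$ depends continuously on $(\x,a,Gm)$ and, for fixed $k$, is bounded in $W^{2,q}$. After the change of variables $\id+X$, the functional $\cF$ is of class $C^2$ in all its arguments, because $U_a\in C^3$ and $h$ is smooth. The regularity claims follow from Lemma \ref{lem:linear} and the implicit function theorem in $H_0^1(D)$.

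We first expand $\cF$. Put
$$n(\varsigma,\psi):=F_+(\varsigma+\psi)-F_+(\varsigma)-f_+(\varsigma)\psi,\qquad\cN_i:=\frac{\mu^{N-2}}2\sum_jc_{ij}(\psi_i)^2-\int_{B_\eta(x_i)}n(U_i-a_i,\psi_i).$$
Using $-\Delta b=\sum_i\omega_i-\rho$ and Newton's theorem, we obtain the exact identity
\begin{equation}\label{eq:expansion}
\begin{aligned}
\cF={}&\int\Big[\tfrac12|\nabla u_0|^2-\phi\Delta u_0+\tfrac12|\nabla\phi|^2+\tfrac1{2s^2}(\phi-m)^2-F_0(x,u)-\rho(1+u_0+\phi)\Big]\\
&-\sum_{i<j}Q_iQ_j\Gamma_{\theta*\theta}(x_i-x_j)+\sum_i\big(e(a_i)+\cN_i\big)+\frac{|D|}{2s}(\bar m-\lambda)^2-J(u),
\end{aligned}
\end{equation}
where
$$e(a):=\int\Big(\tfrac12|\nabla U_a|^2-F_+(U_a-a)\Big)-Qa^{-\kappa}(a-1)+\tfrac12Q^2a^{-2\kappa}\int\theta\,(\Gamma*\theta).$$
The first integral in $e$ has derivative $\int\omega_a=Qa^{-\kappa}$. Hence
$$e'(a)=\kappa Qa^{-\kappa-1}(a-1)+Q\,O(s^\infty),\qquad e''(a)=Q(1+o(1)).$$
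For $|\psi|\le\frac14$, the function $n$ vanishes if $\varsigma\le-\frac14$. For $\varsigma>-\frac14$ and $j+l\le2$ it satisfies
\begin{equation}\label{eq:n}
(1+\varsigma)^j|\partial_\varsigma^j\partial_\psi^ln|\le C(1+\varsigma)^{p-1}+C\varsigma^{p-2}1_{\{0<\varsigma<1,\ j=2\}}.
\end{equation}
At $\varsigma=U_i-a_i$, the first term on the right is at most $Cw_i$. The second has integral at most $CQ^{N/(N-2)}\le C\int w_i$, by the gradient estimate in Lemma \ref{lem:bubble}.

\medskip
$(a):$ The first derivatives of $E$ are those of $\cF$ at fixed $\phi$. This gives $\partial_mE$ and $\partial_\lambda E$. By Lemma \ref{lem:phi}$(a),(b)$,
\begin{equation}\label{eq:field}
\theta*(1+u_0+\phi)(z)+\sum_{j\ne i}Q_j\Gamma_{\theta*\theta}(z-x_j)=\Phi_i(z)+O(\beta)=O(\sigma)
\end{equation}
whenever $d(z)\ge T-\Theta's$ and $|z-x_j|\ge\eta$ for all $j\ne i$.

Differentiate \eqref{eq:expansion} in $a_i$. The term with $F_0$ contributes $O(\int|\partial_ab_i|)=O(Q\delta^2)$. The terms $\sum_j\cN_j$ and $J$ contribute $Q\,O(s^\infty)$, by \eqref{eq:U}, \eqref{eq:sum} and \eqref{eq:n}. The other terms give the stated formula, by \eqref{eq:field}.

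\medskip
$(b):$ First keep $\phi$ fixed and move $x_i$ to $z$. The term with $F_0$ changes by $O(\int b_i)=O(Q\delta^2)$, and $\sum_j\cN_j$ and $J$ change by $Q\,O(s^\infty)$. By \eqref{eq:field}, $\cF$ changes by $Q(\Phi_i(x_i)-\Phi_i(z)+O(\beta))$.

Let $\phi'$ be the solution for $\x'$. Apply Lemma \ref{lem:linear} to the average of the linearizations between $\phi$ and $\phi'$. With Taylor's formula at $\phi'$, it gives
$$|\cF(\x',\xi,\lambda,\phi)-E(\x',\xi,\lambda)|\le C\|\phi-\phi'\|_s^2\le C\big(\|\partial_\phi\cF(\x',\xi,\lambda,\phi)\|_s'\big)^2 .$$
Up to sign, the last derivative is the change of $\rho+\cR_1+\cR_2+\cR_3$ caused by the move. The squared dual norms of the four changes are bounded, in order, by
$$Cs^2Q^2\delta^{-N},\qquad Cs^2\int b_i,\qquad C\int w_i,\qquad Q\,O(s^\infty).$$
For the third we used Lemma \ref{lem:weight}$(b)$ and $\sum_{j\ne i}\sup_{B_\eta(x_j)}b_i\le\sigma$. All four are $O(Q\beta)$.

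\medskip
$(c):$ Let $\dot\phi\in H^1_0(D)$; by density we may take it bounded. We differentiate $\cF$ twice at $t=0$ along
$$x_i+tY(x_i),\qquad a+t\dot a,\qquad(m+t\dot m)\circ(\id+tY)^{-1},\qquad(\phi+t\dot\phi)\circ(\id+tY)^{-1}.$$
Put
$$\mathsf N^2:=\|Y\|^2+Q|\dot a|^2+\|\dot\phi\|^2_{H^1}+s^{-2}\|\dot\phi-\dot m\|_2^2 .$$
Let $\mathfrak q(\dot\xi,\dot\phi)$ denote the expression defining $\mathfrak q$, with $\dot\phi$ in place of $\chi$. We claim that
\begin{equation}\label{eq:second}
\Big|\cF''-\mathfrak q(\dot\xi,\dot\phi)-2\int\dot\phi\,\dv Y\Big|\le o(1)\mathsf N^2+C\int w\dot\phi^2 .
\end{equation}

Change variables by $\id+tY$ in \eqref{eq:expansion}. The Jacobian has first derivative $\dv Y$ and second derivative $O(Y^{*2})$. A profile centered at $x_i$ is now evaluated at $x-x_i+t(Y(x)-Y(x_i))$, and $|Y(x)-Y(x_i)|\le C|x-x_i|Y^*(x_i)$ for $|x-x_i|\le1$. Put $\alpha_i:=|\dot a_i|+Y^*(x_i)$, so that $Q\sum\alpha_i^2\le C\mathsf N^2$. By \eqref{eq:U}, the $j$-th $t$-derivatives of $U_i$ and $b_i$ are $O(\alpha_i^jU_i)$ in $B_\delta(x_i)$. We now go through the terms.
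\begin{itemize}
\item The first two terms contribute nothing. The Dirichlet integral gives $\int|\nabla\dot\phi|^2$, with an error at most $C\int(Y^*|\nabla\phi||\nabla\dot\phi|+Y^{*2}|\nabla\phi|^2)$. This is $o(1)\mathsf N^2$ by Lemma \ref{lem:phi}$(c)$.

\item The two terms containing $m$ give the corresponding terms of $\mathfrak q(\dot\xi,\dot\phi)$, with an error $O(\sigma/s)\mathsf N^2$.

\item The terms $e(a_i)$ give $(1+o(1))Q|\dot a|^2$. The double sum gives $O(\sigma)\mathsf N^2$, by \eqref{eq:sum} and the bound $|x|^j|D^j\Gamma_{\theta*\theta}|\le CH^\sharp$.

\item In the term with $\rho$ we have $1+u_0+\phi=O(\sigma)$, so the derivatives not involving $\dot\phi$ give $O(\sigma)\mathsf N^2$. The others give
$$2Q\sum_i(1+o(1))\dot a_i\int\theta_i\dot\phi-2\sum_iQ_i\int\dot\phi\,\dv\big(\theta_i(Y-Y(x_i))\big).$$
The error in the first sum is $o(1)\mathsf N^2$ by \eqref{eq:trace}. The second sum is bounded by $C\delta\int\rho Y^*|\nabla\dot\phi|\le Cs^{0.8}\mathsf N^2$.

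\item In the term with $F_0$ we may subtract the constant $F(-1)$, since the Jacobian has constant integral. In $K\smallsetminus\cB$ we have $F_0-F(-1)=O(\sigma)$ and $f_0=-1+O(\sigma)$. In $D\smallsetminus\cB$ we have $\partial_tf_0=f'(u_0)+o(1)$. All three functions are bounded in $\cB$. The derivatives $\dot b,\ddot b$ matter only where $u\le0$, hence where every $U_i\le C$. On that set, $\int(\dot b^2+|\ddot b|)\le C\delta^2Q\sum\alpha_i^2$. So this term gives
$$-\int f'(u_0)\dot\phi^2+2\int\dot\phi\,\dv Y,$$
with an error at most $o(1)\mathsf N^2+C\int_\cB\dot\phi^2$.

\item Put $\hat\alpha_i^2:=\alpha_i^2+Q\sum_{j\ne i}H^\sharp(x_i-x_j)\alpha_j^2$, so that $\sum\hat\alpha_i^2\le2\sum\alpha_i^2$. In $B_\eta(x_i)$ we have $|\dot\psi_i|\le|\dot\phi|+C\hat\alpha_i$ and $|\ddot\psi_i|\le C\hat\alpha_i^2$. By \eqref{eq:n} and the smoothness of the $Z_j$,
$$\sum_i|\cN_i''|\le C\sum_i\int w_i(\dot\phi^2+\hat\alpha_i^2)\le C\int w\dot\phi^2+O(s^\infty)\mathsf N^2 .$$

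\item The part of $J$ containing $g_R$ gives $O(s^\infty)\mathsf N^2$, because $u$ is bounded independently of $k$ and $\|Y\|_2\le CR\|Y\|$. In $\int h_Ru$ we do not change variables, and we may assume by mollification that $Y$ is smooth. The second derivative of $u$ is then
$$D^2\phi(Y,Y)+2\nabla\phi\cdot(DY)Y-2\nabla\dot\phi\cdot Y$$
plus a function bounded by $C(p)\sum_i(|\dot a_i|+|Y(x_i)|)^21_{B_\delta(x_i)}$. The $H^2$ norms of $\phi$ on unit balls are at most $C(p)$. The Sobolev inequality and $\|DY\|_\infty\le C\|Y\|$ give $\|Y\|_\infty\le C\|Y\|$. The function $x\mapsto\sup_{B_1(x)}|Y|$ has $L^2$ norm at most $CR\|Y\|$. Hence this part is at most $C(p)R\|h_R\|_2\mathsf N^2=O(s^\infty)\mathsf N^2$, by \eqref{eq:h}.
\end{itemize}
This proves \eqref{eq:second}.

The second differential of $\cG$ equals $\cF''$ when $\dot\phi$ is the derivative of the solution in the transported variables. This derivative satisfies
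$$(-\Delta+s^{-2}-\cV)\dot\phi=s^{-2}\dot m-\mathcal M,$$
where $\mathcal M$ is the mixed derivative of $\cF$ in $\phi$ and $(Y,\dot a)$. Polarizing \eqref{eq:second}, and using \eqref{eq:trace} and Lemma \ref{lem:weight}$(b)$, we get
$$\|\mathcal M\|_s'\le o(1)(\|Y\|+\|\dot\xi\|),\qquad\|\cV S\dot m\|_s'\le Cs\|\dot m\|_2 .$$
By Lemma \ref{lem:linear}, $\|\dot\phi-S\dot m\|_s\le o(1)(\|Y\|+\|\dot\xi\|)$. Inserting this in \eqref{eq:second} and using Lemma \ref{lem:weight}$(b)$ once more gives $(c)$.
\end{proof}

\section{A variational principle for the reduced functional}

\subsection{Coercivity through deformations}

The form $\mathfrak q$ is not positive. The next lemma shows that its negative part can be compensated by a field in $\cX$. A bounded function need not be the divergence of a Lipschitz field, so a truncation is needed to obtain bounds independent of $k$.

\begin{lemma}\label{lem:response}
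There are constants $c_0,C_0>0$ such that, for every $\x\in\cA$ and $\dot\xi\in\Xi-\Xi$, there is $X_{\dot\xi}\in\frac12\cX$ with
$$\|X_{\dot\xi}\|\le C_0\|\dot\xi\|,\qquad\tfrac12\mathfrak q(\dot\xi)+\int S\dot m\,\dv X_{\dot\xi}\ge2c_0\|\dot\xi\|^2 .$$
\end{lemma}

\begin{proof}
Let $\chi:=S\dot m$, so that $|\chi|\le2\gamma$. Picone's inequality $\int|\nabla\chi|^2\ge\int\chi^2(-\Delta\zeta)/\zeta$, together with \eqref{eq:zeta} and $f'(u_0)\le p$, gives
$$\int\big(|\nabla\chi|^2-f'(u_0)\chi^2\big)\ge c\|\chi\|^2_{H^1}-C\int_K\chi^2 .$$
Let $L$ be a small constant, $\theta_L$ a radial mollifier supported in $B_L$, and $K_L:=\{d>T+2L\}$. Integrating along the normals to $\partial D$, we get
$$\int_{d>T-L}\chi^2\le C\int_{K_L}(\theta_L*\chi)^2+CL^2\int|\nabla\chi|^2,$$
with $C$ independent of $L$. Let $\mathsf m$ be the mean of $\theta_L*\chi$ over $K_L$, and put $\chi_0:=(\theta_L*\chi-\mathsf m)1_{K_L}$. Since the boundary layer has measure $O(|D|/R)$,
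$$|D|\mathsf m^2\le C|D|\,\overline{\dot m}^{\,2}+o(1)\|\dot\xi\|^2 .$$
Combining these inequalities with \eqref{eq:trace}, and fixing $L$ small, we obtain
\begin{equation}\label{eq:garding}
\mathfrak q(\dot\xi)\ge4c_0\|\dot\xi\|^2-C_2\|\chi_0\|_2^2 .
\end{equation}

On a bounded smooth domain, Bogovski\u\i's operator is a right inverse of the divergence. It maps the functions in $L^r$ with mean zero boundedly into $W^{1,r}_0$, for all $1<r<\infty$ \cite{bs}. Its bounds for the gradient are invariant under dilations. The domains $R^{-1}K_L$ are images of $\Omega$ under diffeomorphisms that tend to the identity in $C^2$, so the Piola transform makes these bounds uniform. Hence there is $X_0\in W^{1,4}_0(K_L)$ with
$$\dv X_0=\chi_0,\qquad\|DX_0\|_r\le C\|\chi_0\|_r\quad\text{for }r=2,4.$$

Extend $X_0$ by zero. Let $\mathsf M$ be the Hardy--Littlewood maximal function of $|DX_0|$, and let $\iota:=s^{2.05}$. We have
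$$|X_0(x)-X_0(z)|\le C|x-z|(\mathsf M(x)+\mathsf M(z)),\qquad|X_0(x)|\le C\dist(x,\R^N\smallsetminus K_L)\,\mathsf M(x).$$
The second bound holds because the complement of $K_L$ has uniformly positive density at each of its points. So $X_0$ is $C\iota$-Lipschitz on $\{\mathsf M\le\iota\}\cup(\R^N\smallsetminus K_L)$. Let $X_1$ be a $C\iota$-Lipschitz extension from this set. Since $|\chi_0|\le4\gamma$,
$$\|DX_1-DX_0\|_2^2\le C\int_{\mathsf M>\iota}\mathsf M^2\le C\iota^{-2}\|\chi_0\|_4^4\le C(\gamma/\iota)^2\|\chi_0\|_2^2=o(1)\|\chi_0\|_2^2 .$$
Set $X_{\dot\xi}:=C_2\,\theta_L*X_1$. It belongs to $\frac12\cX$, because $\iota=o(s^2)$. Also
$$X_{\dot\xi}^*(x)^2\le C\int(1+|x-z|)^{-2N}|DX_1(z)|^2\,dz,$$
so $\|X_{\dot\xi}\|\le C\|\chi_0\|_2\le C_0\|\dot\xi\|$. Finally,
$$\int\chi\,\dv X_{\dot\xi}=C_2\int\chi_0\,\dv X_1=(C_2+o(1))\|\chi_0\|_2^2 .$$
With \eqref{eq:garding}, this proves the lemma.
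\end{proof}

\subsection{A max-min-max theorem}

Put $\eps_0:=c_0/(12C_0^2)$ and
$$\cE(\x,\lambda):=\inf_{\xi\in\Xi}\ \sup_{X\in\cX}\ \big[\cG(\x,\lambda;X,\xi)-\eps_0\|X\|^2\big].$$
This function is continuous by Theorem \ref{thm:reduction}$(a)$. From now on, $(\x,\lambda)$ is a maximum point of $\cE$ on $\cA\times[-\gamma/4,\gamma/4]$. We omit it from the notation when possible.

If $X\in\cX$, then $|H(z+X(z)-y-X(y))-H(z-y)|\le Cs^2H^\sharp(z-y)$, and the Jacobian of $\id+X$ is $1+O(s^2)$. So transporting $\x$, $m$ and $z$ by $\id+X$ changes $\Phi_i(z)$ by $O(s^2\sigma)$, provided $|z-x_j|\ge\eta$ for all $j\ne i$. If $\x'\in\cA$ arises by replacing $x_i$ with $z$, Theorem \ref{thm:reduction}$(b)$ therefore gives
\begin{equation}\label{eq:move}
\cG(\x',\lambda;X,\xi)-\cG(\x,\lambda;X,\xi)=Q\big(\Phi_i(x_i)-\Phi_i(z)+O(\beta)\big)\qquad\text{for all }X\in\cX,\ \xi\in\Xi .
\end{equation}
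Here $\Phi_i$ is formed with $\x$ and $m$, and it satisfies
\begin{equation}\label{eq:PhiPi}
\Pi_i-s^2-\gamma\le\Phi_i\le\Pi_i+\gamma .
\end{equation}

\begin{lemma}\label{lem:interior}
The configuration $\x$ is an interior point of $\cA$.
\end{lemma}

\begin{proof}
Since $\int Q\sum_jH(\cdot-x_j)=s^2|D|$, there is $z_0\in K$ with $Q\sum_jH(z_0-x_j)\le2s^2$. By Lemma \ref{lem:admissible}$(a)$, any $x_i$ may be moved to $z_0$. If $\Pi_i(x_i)>4s^2$, this move increases $\cE$, by \eqref{eq:move} and \eqref{eq:PhiPi}. Hence Lemma \ref{lem:admissible}$(b)$ applies.
\end{proof}

Let $\cT(\xi):=\partial_X\cG(0,\xi)$, and let
$$P(\xi):=\sup_{X\in\cX}\big[\cG(X,\xi)-E(\xi)-\eps_0\|X\|^2\big]\ge0,$$
so that $\cE=\inf_\Xi(E+P)$. We apply Theorem \ref{thm:reduction}$(c)$ at the transported points, using
$$\id+X+tY=\big(\id+tY\circ(\id+X)^{-1}\big)\circ(\id+X).$$
After polarization, this gives
\begin{align}
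|\partial_X^2\cG(X,\xi)[Y,Y']|&\le o(1)\|Y\|\|Y'\|\qquad\text{for }X\in2\cX,\label{eq:XX}\\
\Big|\cT(\xi)Y-\cT(\xi')Y-\int S(m-m')\dv Y\Big|&\le o(1)\|\xi-\xi'\|\|Y\|.\label{eq:Xxi}
\end{align}
By Taylor's formula and Lemma \ref{lem:response}, for $\xi,\xi'\in\Xi$,
\begin{equation}\label{eq:key}
E(\xi)-E(\xi')-E'(\xi')(\xi-\xi')+\big(\cT(\xi)-\cT(\xi')\big)X_{\xi-\xi'}\ge c_0\|\xi-\xi'\|^2 .
\end{equation}
Testing the definition of $P$ with $\pm2X$ and with $X/4$, and using \eqref{eq:XX}, we get
\begin{equation}\label{eq:P}
|\cT(\xi)X|\le\tfrac12P(\xi)+3\eps_0\|X\|^2\ \text{ on }\tfrac12\cX,\qquad\cT(\xi)X\le4P(\xi)+\tfrac{\eps_0}3\|X\|^2\ \text{ on }\cX .
\end{equation}

The following lemma is the central step.

\begin{lemma}\label{lem:balance}
There is $\xi_*\in\Xi$ with $\cT(\xi_*)=0$ and $E(\xi_*)=\cE$.
\end{lemma}

\begin{proof}
Call $\xi$ an $\eps$-minimizer if $E(\xi)+P(\xi)\le\cE+\eps$.

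\emph{Step 1. For all $Y\in\cX$ and $\eps>0$, there is an $\eps$-minimizer $\xi$ with}
\begin{equation}\label{eq:step1}
\cT(\xi)Y-\tfrac{\eps_0}2\|Y\|^2-\tfrac16P(\xi)<\eps .
\end{equation}
In this step the constants in $O(t)$ may depend on $p$ and $k$. By Lemma \ref{lem:interior}, $\x_t:=(\id+tY)\x\in\cA$ for small $t>0$. Hence $\cE(\x_t,\lambda)\le\cE$. Composition with $\id+tY$ is a bijection of $\Xi$. So there is $\xi=(a,m)\in\Xi$ such that
$$\cG\big(\x_t,\lambda;X',(a,m\circ(\id+tY)^{-1})\big)-\eps_0\|X'\|^2\le\cE+t^2\qquad\text{for all }X'\in\cX .$$
Choose $X\in\cX$ with
\begin{equation}\label{eq:choice}
\cG(X,\xi)-\eps_0\|X\|^2\ge E(\xi)+\max\{P(\xi)-t^2,0\}.
\end{equation}
Take $X':=(1-C_3ts^2)X\circ(\id+tY)^{-1}$. For a suitable $C_3=C_3(N)$, the definition of the norm shows that $X'\in\cX$ and $\|X'\|\le\|X\|$. With $Y':=Y-C_3s^2X$ we have
$$(\id+X')\circ(\id+tY)=\id+X+tY'.$$
Therefore
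$$\cG(X+tY',\xi)-\eps_0\|X\|^2\le\cE+t^2\le E(\xi)+P(\xi)+t^2 .$$
Comparing with \eqref{eq:choice}, we see that $\xi$ is an $O(t)$-minimizer and that $\partial_X\cG(X,\xi)Y'\le O(t)$. By \eqref{eq:XX},
$$\cT(\xi)Y\le C_3s^2\,\cT(\xi)X+o(1)(\|X\|^2+\|Y\|^2)+O(t).$$
By \eqref{eq:choice} and \eqref{eq:XX}, $\cT(\xi)X\ge\frac23\eps_0\|X\|^2$. With \eqref{eq:P}, this gives $\|X\|^2+\cT(\xi)X\le CP(\xi)$. So \eqref{eq:step1} holds for small $t$.

\emph{Step 2. An inequality for averages.} Let $\langle\cdot\rangle$ be the average with respect to a probability measure on finitely many $\eps$-minimizers. Put $\hat\xi:=\langle\xi\rangle$ and $\mathrm{Var}:=\langle\|\xi-\hat\xi\|^2\rangle$. Averaging \eqref{eq:key} with $\xi'=\hat\xi$, and using \eqref{eq:P}, we get
$$\langle E\rangle+\tfrac12\langle P\rangle+\tfrac12P(\hat\xi)\ge E(\hat\xi)+\tfrac{c_0}2\mathrm{Var}.$$
On the other hand, $\langle E\rangle+\langle P\rangle\le E(\hat\xi)+P(\hat\xi)+\eps$. By \eqref{eq:Xxi},
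$$|\cT(\hat\xi)Y-\langle\cT\rangle Y|\le o(1)\sqrt{\mathrm{Var}}\,\|Y\|.$$
We estimate $P(\hat\xi)$ with this inequality and \eqref{eq:XX}. Altogether,
\begin{equation}\label{eq:var}
\tfrac12\langle P\rangle+\tfrac{c_0}4\mathrm{Var}\le\tfrac32\sup_{Y\in\cX}\Big[\langle\cT\rangle Y-\tfrac{\eps_0}2\|Y\|^2\Big]+\eps .
\end{equation}

\emph{Step 3. Conclusion.} The set $\cX$ is convex, and compact for uniform convergence. The functional $\cT(\xi)$ is continuous on it, being a sum of point values of $Y$ and of integrals of $Y$ and $DY$ against integrable functions. The norm $\|Y\|$ is lower semicontinuous. So the left-hand side of \eqref{eq:step1} is concave and upper semicontinuous in $Y$.

We use the following theorem of Fan \cite{f}. Consider a family of concave upper semicontinuous functions on a compact convex set. If at each point some member is negative, then a finite convex combination of members is negative everywhere.

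By Step 1, there is thus an average as in Step 2 for which the supremum in \eqref{eq:var} is at most $\frac16\langle P\rangle+\eps$. Then $\langle P\rangle\le10\eps$. As $\eps$ is arbitrary, there are $\xi_n\in\Xi$ with $P(\xi_n)\to0$ and $E(\xi_n)\to\cE$.

Apply \eqref{eq:var} to the uniform measure on $\{\xi_n,\xi_{n'}\}$. By \eqref{eq:P}, its right-hand side tends to $0$ as $n,n'\to\infty$. So $(\xi_n)$ converges to some $\xi_*\in\Xi$, and $E(\xi_*)=\cE$. By \eqref{eq:Xxi} and \eqref{eq:P}, $\cT(\xi_*)X\le\frac{\eps_0}3\|X\|^2$ for all $X\in\cX$. Replacing $X$ by $\pm tX$ and letting $t\to0$ gives $\cT(\xi_*)=0$.
\end{proof}

\begin{theorem}\label{thm:principle}
At $(\x,\xi_*,\lambda)$ the following hold.
\begin{itemize}
\item[$(a)$] $E'(\xi_*)(\xi-\xi_*)\ge0$ for all $\xi\in\Xi$.
\item[$(b)$] $\partial_\x E=0$, and $(\lambda'-\lambda)\,\partial_\lambda E\le0$ for all $|\lambda'|\le\gamma/4$.
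\item[$(c)$] $\Phi_i(x_i)\le\ell+C\beta$ for all $i$, where $\ell:=\min_{\{d\ge T/2\}}\Phi$.
\end{itemize}
\end{theorem}

\begin{proof}
$(a):$ By \eqref{eq:XX}, \eqref{eq:Xxi} and $\cT(\xi_*)=0$, we have $P(\xi)\le C\|\xi-\xi_*\|^2$. Since $E+P\ge E(\xi_*)$ on $\Xi$, $(a)$ follows.

Now \eqref{eq:key} and \eqref{eq:XX} give, for every $\xi\in\Xi$ and $X:=X_{\xi-\xi_*}$,
\begin{equation}\label{eq:growth}
\cG(\x,\lambda;X,\xi)-\eps_0\|X\|^2\ge\cE+\tfrac{c_0}2\|\xi-\xi_*\|^2,\qquad\|DX\|_\infty\le C\|\xi-\xi_*\|.
\end{equation}

$(b):$ Suppose that $E(\cdot,\xi_*,\cdot)$ has positive derivative in a direction that points from $(\x,\lambda)$ into $\cA\times[-\gamma/4,\gamma/4]$. Move $(\x,\lambda)$ a small distance $t$ in that direction. For $\xi$ in a fixed neighborhood of $\xi_*$, the left-hand side of the first inequality in \eqref{eq:growth} increases by at least a fixed positive multiple of $t$. This follows from Theorem \ref{thm:reduction}$(a)$ and the smallness of $DX$. For the other $\xi$ it changes by $O(t)$, and it exceeded $\cE$ by a fixed amount. So $\cE$ increases, a contradiction. With Lemma \ref{lem:interior}, this proves $(b)$.

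$(c):$ Let $z$ be a point where $\ell$ is attained. Comparison with the point $z_0$ of Lemma \ref{lem:interior} gives $\Pi_i(z)\le3s^2+2\gamma$. So replacing $x_i$ by $z$ yields a configuration $\x'\in\cA$.

Splitting $H$ at $|x|=\delta$, we see that the potentials formed with $\xi$ and with $\xi_*$ differ by
$$|s^{-2}H*(m-m_*)|\le C\beta+Cs^{-2}\delta^{2-N}\|\xi-\xi_*\|.$$
Insert this in \eqref{eq:move}, add \eqref{eq:growth}, and use Young's inequality. Since $Q=O(s^\infty)$, we obtain
$$\cE(\x',\lambda)\ge\cE+Q\big(\Phi_i(x_i)-\Phi_i(z)-C\beta\big),$$
with $\Phi_i$ formed with $\xi_*$. As $\Phi_i(z)\le\ell$ and $\cE(\x',\lambda)\le\cE$, $(c)$ follows.
\end{proof}

\section{The proof of the main results}

Write $\xi_*=(a,m)$, and let $\phi$, $\phi_1$ and $u$ be the corresponding functions. Recall that
\begin{equation}\label{eq:phi1}
-\Delta\phi_1=\rho-1_K+s^{-2}(m-\phi_1)+\cR_1\ \text{ in }D,\qquad|\phi_1|\le C\sigma .
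\end{equation}
By Theorems \ref{thm:principle}$(a)$ and \ref{thm:reduction}$(a)$,
\begin{equation}\label{eq:clamp}
m=\max\{-\gamma,\min\{\gamma,\phi-s^2\nu\}\},\qquad s^2|\nu|\le2s\gamma\le\beta .
\end{equation}
Apply Lemma \ref{lem:phi}$(b)$ with the uniform density on $B_{2\delta}$. Together with Theorem \ref{thm:principle}$(c)$, it shows that
\begin{equation}\label{eq:level}
\Phi_i(x_i)=\ell+O(\beta),
\end{equation}
and that the nonnegative function $\Phi-\ell$ has mean $O(\beta)$ over $B_{2\delta}(x_i)$. Hence $\theta*\Phi\le\ell+C\beta$ on $\Sigma:=\bigcup_i\overline B_\delta(x_i)$. By Lemma \ref{lem:phi}$(a)$,
\begin{equation}\label{eq:twosided}
\phi_1\ge\ell-C\beta\ \text{ in }\overline K,\qquad\phi_1\le\ell+C\beta\ \text{ in }\Sigma .
\end{equation}

\begin{lemma}\label{lem:bulk}
We have $\nu=0$, $\ell=O(\beta)$, $a_i=1+O(\beta)$ and $\partial_{a_i}E=0$. Moreover, $\phi_1=O(\beta)$ in $K_1:=\{d\ge T+\sqrt s\}$.
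\end{lemma}

\begin{proof}
The open set $K\cap\{\phi_1>\max\{\ell+C\beta,-3\gamma\}\}$ does not meet $\Sigma$. By \eqref{eq:phi1}, on this set
$$\Delta\phi_1\ge1-4\gamma s^{-2}-C\sigma>\tfrac12 .$$
For $z\in K_1$, the function $\phi_1-|\cdot-z|^2/(8N)$ attains its maximum over $\overline B_{\sqrt s}(z)$ at an interior point, because $\sigma=o(s)$. That point cannot lie in the above set. Hence
$$\phi_1\le\max\{\ell+C\beta,-3\gamma\}\qquad\text{in }K_1 .$$
Now integrate \eqref{eq:phi1} over $D$. The boundary flux is at most $C(p)|D|/R$, and $kQ=|D|$. So
\begin{equation}\label{eq:charge}
s^{-2}(\bar\phi_1-\bar m)=\frac1k\sum_i(a_i^{-\kappa}-1)+\overline{\cR_1}+O(s^\infty)=O(\sigma).
\end{equation}
In particular $|\bar\phi_1|\le2\gamma$. With \eqref{eq:twosided}, we conclude that
$$|\ell|\le3\gamma,\qquad\phi_1=\ell+O(\beta)\ \text{ in }K_1,\qquad\bar m=\ell+O(\beta).$$

By \eqref{eq:level}, $\partial_{a_i}E=\kappa Q(a_i-1+\ell+O(\beta))$. Since $\gamma=o(s^2)$, Theorem \ref{thm:principle}$(a)$ excludes $|a_i-1|=s^2$. So $\partial_{a_i}E=0$ and $a_i=1-\ell+O(\beta)$. As $\bar b=O(\delta^2)$ and $f'(-1)=p$, identity \eqref{eq:charge} improves to
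$$s^{-2}(\bar\phi-\bar m)=(\kappa+p)\ell+O(\beta).$$
If $\ell\ge-\gamma/2$, then \eqref{eq:clamp} gives $m\le\phi-s^2\nu$ in $K_1\smallsetminus\cB$. The rest of $D$ has measure $O(s^\infty)|D|$. Hence $\nu\le(\kappa+p)\ell+C\beta$. In the same way, $\nu\ge(\kappa+p)\ell-C\beta$ if $\ell\le\gamma/2$.

Since $s\nu=\ell-\lambda+O(\beta)$ and $|\lambda|\le\gamma/4$, these two statements exclude $|\ell|>\gamma/2$. Therefore
$$\nu=(\kappa+p)\ell+O(\beta),\qquad\ell=\lambda+O(\beta).$$
Theorem \ref{thm:principle}$(b)$ with $\lambda'=0$ says that $\nu\lambda\le0$. Thus $\lambda=O(\beta)$ and $\ell=O(\beta)$. In particular $|\lambda|<\gamma/4$, and the same theorem gives $\nu=0$.
\end{proof}

\begin{lemma}\label{lem:small}
We have $\|\phi\|_\infty\le C\beta$. Hence $m=\phi$.
\end{lemma}

\begin{proof}
We first estimate $\phi_2:=G\cR_2$. In $B_\eta(x_i)$ write $\psi_i=\epsilon_i+\phi_2$, where
$$\epsilon_i:=a_i+u_0+b-U_i+\phi_1+G\cR_3 .$$
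Lemma \ref{lem:phi}$(a),(b)$ with $\vartheta=\theta$, together with \eqref{eq:level} and Lemma \ref{lem:bulk}, gives
$$\epsilon_i(x_i)=a_i-1+\Phi_i(x_i)+O(\beta)=O(\beta).$$
By \eqref{eq:sum} and \eqref{eq:phi1}, the gradient of $\epsilon_i-G\cR_3$ is $O(1/\eta)$. So $\epsilon_i$ is $O(\beta)$ in $B_{\beta\eta}(x_i)$ and $O(1)$ in $B_\eta(x_i)$.

Let $\cV$ be the operator of Lemma \ref{lem:linear} with
$$V:=\sum_i1_{B_\eta(x_i)}\int_0^1f_+'(U_i-a_i+t\psi_i)\,dt .$$
Then $(1-G\cV)\phi_2=G\cV\big(\sum_i\epsilon_i1_{B_\eta(x_i)}\big)$, which is $O(\beta)$ by Lemma \ref{lem:weight}$(a)$. Hence $\phi_2=O(\beta)$, and
\begin{equation}\label{eq:diff}
|\phi-\phi_1|\le C\beta1_\cB+O(s^\infty).
\end{equation}

It remains to bound $\phi_1$ outside $K_1$. As $\nu=0$, \eqref{eq:clamp} gives $\min\{\phi,0\}\le m\le\max\{\phi,0\}$.

In $\mathcal O:=(D\smallsetminus K_1)\smallsetminus\Sigma$ we have $\rho=b=0$. So \eqref{eq:phi1} and \eqref{eq:diff} give
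$$-\Delta\phi_1\le(f'(u_0)+o(1))\phi_1+\beta\qquad\text{in }\mathcal O\cap\{\phi_1>0\}.$$
On $\partial\mathcal O$ we have $\phi_1\le C\beta$, by \eqref{eq:twosided} and Lemma \ref{lem:bulk}. Let $t:=\max_{\overline{\mathcal O}}\phi_1/\zeta$. If $t$ exceeded a large multiple of $\beta$, then $\phi_1-t\zeta$ would have an interior maximum. By \eqref{eq:zeta} it would be strictly subharmonic near that point, which is impossible. Thus $\phi_1\le C\beta$ in $D$.

For the lower bound, let $\tilde\phi:=\phi_1+G1_\cB=\phi_1+O(s^\infty)$. Note that $-\Delta G1_\cB=1_\cB+O(s^\infty)$. We have $\rho,b\ge0$, the function $f_0$ is nondecreasing in its second variable, and $\beta=o(s^2)$. So \eqref{eq:phi1} and \eqref{eq:diff} give
$$-\Delta\tilde\phi\ge(f'(u_0)+o(1))\tilde\phi-\beta\qquad\text{in }\{0<d<T\}\cap\{\tilde\phi<0\}.$$
By \eqref{eq:twosided}, $\tilde\phi\ge-C\beta$ on $\overline K\cup\partial D$. The same comparison with $\zeta$ gives $\tilde\phi\ge-C\beta$ in $D$.

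Therefore $|\phi|\le C\beta<\gamma$, and \eqref{eq:clamp} gives $m=\phi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
Theorem \ref{thm:main1} is the case $A=1$, $g=0$, $u_\partial=0$ of Theorem \ref{thm:main2}, so we prove the latter. Only finitely many conditions have been imposed on $p^*-p$, and they depend only on $\Omega$ and $A$. They define $p_0$.

By Theorem \ref{thm:principle} and Lemma \ref{lem:bulk}, $\cF$ is stationary with respect to $\x$, $a$ and $\phi$. Vary $x_i$ and $a_i$, and adjust $\phi$ so that $u$ remains fixed. Since $m=\phi$, only the third term of \eqref{eq:F} contributes to the derivative. Hence
$$\sum_{j=0}^Nc_{ij}(\psi_i)\,\partial c_{ij}(\psi_i)=0\qquad\text{for }\partial=\partial_{a_i},\partial_{x_i^1},\dots,\partial_{x_i^N}.$$
Here $c_{ij}(\psi_i)=\int Z_j(y)\big(u(x_i+\mu y)-U_{a_i}(\mu y)+a_i\big)\,dy$, and $\psi_i=O(\sigma)$ in $B_\eta(x_i)$. By Lemma \ref{lem:bubble} and an integration by parts,
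$$-\tau\,\partial_{a_i}c_{ij}(\psi_i)=\int Z_j\cZ_0+o(1),\qquad\tau\mu\,\partial_{x_i^l}c_{ij}(\psi_i)=\int Z_j\cZ_l+o(1).$$
This matrix is close to the identity, so all $c_{ij}(\psi_i)$ vanish. The equation $\partial_\phi\cF=0$ now reads $I'(u)=0$, that is, $u$ solves \eqref{eq:rescaled}. By construction,
$$-2\le\min u\le-\tfrac12,\qquad1\le\max u\le C/\tau .$$
Since $M=(kQ/|\Omega|)^{2/(N(p-1))}$, undoing the scaling gives a solution $u_k$ of \eqref{eq:problem} with the stated bounds.

Finally, let $h\in L^q(\Omega)$ be arbitrary; we may assume $q<\infty$. Approximate it in $L^q$ by smooth functions $h_n$. Neither $k_0$ nor the above bounds depend on $n$. For fixed $k\ge k_0$, the corresponding solutions are bounded in $L^\infty(\Omega)$, hence in $W^{2,q}(\Omega)$. A subsequence converges uniformly and in $H^1(\Omega)$ to a solution of \eqref{eq:problem} with the same bounds.
\end{proof}

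\end{document}
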